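\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{a4wide}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\OO{\mathcal O}
\def\Kb{\overline K}
\def\eps{\varepsilon}

\begin{document}

\title[Binomial Thue--Mahler equations]{Binomial Thue--Mahler equations have a number of solutions bounded independently of the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Thue--Mahler equation given by a binomial $ax^n+by^n$, $n\ge3$, over an arbitrary number field. We prove that the number of its solutions, up to unit multiples, is bounded in terms of the number $s$ of places involved, and of nothing else. This settles the binomial case of Siegel's conjecture on equations with few terms, in its version for Thue--Mahler equations over number fields. For $n$ large compared with $s$ the bound is polynomial in $s$. We then remove the exponent from the Evertse--Silverman bound for superelliptic equations. The paper ends with what the method does, and does not, give for forms with more terms.
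\end{abstract}

\maketitle

\section{Statement of results}

For a number field $K$ of degree $d$, and a finite set $S$ of places of $K$ containing the infinite ones, let $s=|S|$ and let $\OO_S$ be the ring of $S$-integers. A binary form $F$ with coefficients in $\OO_S$ gives rise to the {\it Thue--Mahler equation}
\begin{equation}\label{E-TM}
F(x,y)\in\OO_S^*,\qquad x,y\in\OO_S.
\end{equation}
Two solutions are in the same {\it class} if one is a unit multiple of the other. The coordinates of a solution generate the unit ideal, so its class is determined by the ratio $x:y$. Throughout, $C$ denotes a positive absolute constant, not always the same one.

Our main result concerns forms with two terms.

\begin{Thm}\label{T-1}
Let $n\ge3$, let $a,b\in\OO_S$ be nonzero, and let $F(x,y)=ax^n+by^n$. Then \eqref{E-TM} has at most $(2s)^{Cs}$ classes of solutions. If $n\ge Cs^4$, it has at most $Cs^{23}$ classes.
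\end{Thm}

Pell's equation shows that $n=2$ must be excluded. For general forms no such bound is possible, since $x^n+(y-x)(y-2x)\cdots(y-nx)$ takes the value $1$ at the $n$ points $(1,j)$. For irreducible forms of degree $n\ge3$, Evertse \cite{E97} obtained the bound $(5\cdot10^6n)^s$.

Siegel \cite{Si29} conjectured that the number of integer points on a curve of positive genus can be bounded in terms of the number of terms in its equation. Cubic Thue equations $F(x,y)=c$ show that some dependence on $c$ has to be allowed; see the account in \cite{Beng}. With this proviso, Mueller and Schmidt \cite{MS} proved the conjecture for Thue equations over $\Z$, and their bounds were refined in \cite{AB,Beng}. For binomials over $\Z$, the work begun by Siegel \cite{Si37} led to Bennett's theorem \cite{Ben} that $|ax^n-by^n|=1$ has at most one solution in positive integers.

These results depend on the fact that a polynomial with few terms has few {\it real} roots. At a complex place, or at a prime $p\equiv1\pmod n$, all $n$ roots of a binomial may be approximable, and the usual arguments allow a few solutions for each root. We know of no earlier bound independent of $n$, $a$ and $b$ for $ax^n+by^n=1$ even over $\Z[i]$.

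\begin{Cor}\label{C-1}
Let $n\ge3$.
\begin{enumerate}[(i)]
\item For nonzero algebraic integers $a,b\in K$, the equation $ax^n+by^n=1$ has at most $(2d)^{Cd}$ solutions in algebraic integers $x,y\in K$.
\item For nonzero $a,b,c\in\Z$, where $c$ has $\omega$ distinct prime factors, the equation $ax^n+by^n=c$ has at most $(2\omega+2)^{C(\omega+1)}$ solutions in coprime $x,y\in\Z$.
\end{enumerate}
\end{Cor}

Part (ii) may be compared with the bound $Cn^{1+\omega}$ of Bombieri and Schmidt \cite{BoS} for irreducible forms. For binomials, Evertse \cite{E82} gave a bound linear in the number of $n$-th roots of unity modulo $c$, a number which can be as large as $n^\omega$.

In our next result the coefficients $a$ and $b$ are allowed to move in a finitely generated group. We write $K^{*n}$ for the group of nonzero $n$-th powers in $K$.

\begin{Thm}\label{T-2}
Let $n\ge3$, let $\Gamma$ be a subgroup of $K^*$ generated by $r\ge1$ elements, and put $t=r+s$. Then the equation
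\begin{equation}\label{E-unit}
x+y=1,\qquad x,y\in\OO_S\cap\Gamma K^{*n},
\end{equation}
has at most $(2t)^{Ct}$ solutions.
\end{Thm}

For $\Gamma=\OO_S^*$, equations of this kind were studied from the effective point of view by Gy\H{o}ry and Pint\'er \cite{GP}. They include the $S$-unit equation, so by \cite{EST} the bound in Theorem \ref{T-2} cannot be made polynomial in $t$, however large $n$ is.

\begin{Cor}\label{C-2}
Let $n\ge3$, and let $f\in\OO_S[T]$ be monic, with discriminant in $\OO_S^*$ and with at least two roots in $K$. Suppose that the class group of $K$ is generated by $\rho\ge0$ elements. Then there are at most $(2s+2\rho)^{C(s+\rho)}$ elements $x\in\OO_S$ for which $f(x)=\eps y^n$ with some $\eps\in\OO_S^*$ and $y\in K^*$.
\end{Cor}

The corresponding bound of Evertse and Silverman \cite{ES} contains a power of $n$ whose exponent grows with $s$.

Both theorems rest on an approximation result. For a place $v$ of $K$, let $|\cdot|_v$ be the $[K_v:\Q_v]/d$-th power of the absolute value at $v$ that extends a standard absolute value of $\Q$. Then $|\cdot|_v$ satisfies the triangle inequality, the product formula holds, and
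\[
h(X)=\sum_v\log\max\{1,|X|_v\}
\]
is the absolute logarithmic {\it Weil height} of $X\in K$.

\begin{Thm}\label{T-3}
Let $v$ be a place of $K$, let $\Gamma$ be a subgroup of $K^*$ generated by $r\ge1$ elements, let $0<\delta\le1$, and let $n\ge2^{15}\delta^{-2}$ be an integer. Then at most $(256r/\delta)^{20r}$ elements $X\in\Gamma K^{*n}$ satisfy
\begin{equation}\label{E-adm}
\log|X-1|_v\le-\delta h(X)\qquad\text{and}\qquad h(X)\ge4\delta^{-1}\log n.
\end{equation}
\end{Thm}

The proof treats all the $n$-th roots together. They lie in one extension of $K$ of degree at most $n^{r+1}$. So Roth's method in $2r+2$ variables, with a different root in each variable, confines the heights of the solutions to boundedly many intervals. Solutions belonging to different roots are not separated by the usual gap principle. We show instead that those of comparable height generate a group of bounded rank.

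Several of the ingredients are familiar. The quantitative use of Roth's method follows Bombieri and van der Poorten \cite{BP} and \cite[Chapter 6]{BG}. Mosunov \cite{Mo} applied the Thue--Siegel principle to different roots lying in one field, and obtained absolute bounds for Galois forms when the right-hand side involves a sufficiently large prime power. Our use of the box principle to produce powers of numbers of small height is in the spirit of Bombieri \cite{Bo}. The division of a finitely generated group into cosets modulo $q$-th powers goes back to Siegel and Mahler.

We do not settle the analogue of Theorem \ref{T-1} for general forms with three or more terms. Section \ref{S-more} treats a special case, and explains the obstacle to the rest.

\section{Proof of Theorem \ref{T-1} and Corollary \ref{C-1}}\label{S-pf1}

In this section and the next we assume Theorem \ref{T-3}, which is proved independently in Section \ref{S-pf3}. Note that $d\le2s$. We use three known facts.
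\begin{enumerate}[(a)]
\item The field $K$ contains at most $2d^2\le8s^2$ roots of unity. This follows from the inequality $\varphi(w)\ge\sqrt{w/2}$.
\item There is an absolute constant $c_0>0$ such that $h(\gamma)\ge c_0/s^2$ for every $\gamma\in K^*$ that is not a root of unity. This is a weak form of Dobrowolski's theorem \cite{Do}.
\item If $F$ has degree $n$ and at least three pairwise nonproportional linear factors over $\Kb$, then \eqref{E-TM} has at most $(2^{33}n^2)^{8s}$ classes of solutions. This is the two-variable case of Evertse's theorem on decomposable form equations \cite{E95}.
\end{enumerate}

Theorem \ref{T-3} enters through the following consequence.

\begin{Lem}\label{L-large}
Let $\Gamma\subset K^*$ be a group generated by $r\ge1$ elements, and let $n\ge2^{17}s^2$. Then at most $s(512rs)^{20r}$ elements $X\in\Gamma K^{*n}$ satisfy $h(X)\ge8s\log n$ and $1/(1-X)\in\OO_S$.
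\end{Lem}

\begin{proof}
For such an $X$ put $z=1/(1-X)$. As $z\in\OO_S$, we have
\[
\sum_{v\in S}\log\max\{1,|z|_v\}=h(z)\ge h(X)-\log2\ge\tfrac12h(X).
\]
So \eqref{E-adm} holds with $\delta=1/(2s)$ for at least one $v\in S$. Now apply Theorem \ref{T-3} to each place in $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-1}]
Since $\log n\le4n^{1/4}$, there is an absolute constant $c_1\ge2^{17}$ such that
\begin{equation}\label{E-n}
\frac{16s\log n}{n}<\frac{c_0}{s^2}\qquad\text{for all }n\ge c_1s^4.
\end{equation}
If $n<c_1s^4$, then (c) gives at most $(2s)^{Cs}$ classes. So suppose that $n\ge c_1s^4$.

At most two classes have $xy=0$. To every other class we attach the number
\[
X=-\frac ab\Bigl(\frac xy\Bigr)^n,\qquad\text{for which}\qquad\frac1{1-X}=\frac{by^n}{ax^n+by^n}\in\OO_S.
\]
By (a), each value of $X$ comes from at most $8s^2$ classes. Lemma \ref{L-large}, with $\Gamma$ generated by $-a/b$, shows that at most $s(512s)^{20}$ values have $h(X)\ge8s\log n$.

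Suppose that two solutions $(x,y)$ and $(x',y')$ give values $X$ and $X'$ of height less than $8s\log n$. The number $\gamma=xy'/(x'y)$ satisfies $\gamma^n=X/X'$, so $h(\gamma)<16s(\log n)/n$. By \eqref{E-n} and (b), it is a root of unity. Hence such solutions lie in at most $8s^2$ classes. Altogether there are at most
\[
2+8s^2\bigl(1+s(512s)^{20}\bigr)\le Cs^{23}
\]
classes, which proves both assertions.
\end{proof}

For Corollary \ref{C-1}(i), let $S$ consist of the infinite places, so that $s\le d$. Two solutions in one class differ by an $n$-th root of unity in $K$, and there are at most $2d^2$ of these. For (ii), take $K=\Q$ and let $S$ consist of $\infty$ and the primes dividing $c$. Each class then contains at most two coprime pairs of integers.

\section{Proof of Theorem \ref{T-2} and Corollary \ref{C-2}}\label{S-pf2}

Here we also need the theorem of Beukers and Schlickewei \cite{BeS}: a finitely generated subgroup of $K^*\times K^*$ of rank $k$ contains at most $2^{8k+8}$ pairs $(x,y)$ with $x+y=1$.

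\begin{proof}[Proof of Theorem \ref{T-2}]
Choose an absolute constant $c_2$ so large that $n\ge(2t)^{c_2}$ implies
\begin{equation}\label{E-n2}
n\ge2^{17}s^2\qquad\text{and}\qquad\frac{18rs\log n}{\sqrt n}<\frac{c_0}{s^2}.
\end{equation}

Suppose first that $n<(2t)^{c_2}$. There are at most $n^{2r}$ possibilities for the pair of cosets $(xK^{*n},yK^{*n})$. Fix one of them, containing a solution $(x_0,y_0)$ say. The sets
\[
\mathfrak a=\{u\in K: x_0u^n\in\OO_S\},\qquad\mathfrak b=\{w\in K: y_0w^n\in\OO_S\}
\]
are defined by lower bounds on valuations, and are fractional ideals of $\OO_S$. Every ideal class contains a prime ideal. So, on adding at most two places to $S$, we get a set $S'$ for which $\mathfrak a\OO_{S'}$ and $\mathfrak b\OO_{S'}$ are principal, with generators $u_0$ and $w_0$ say. Then $a=x_0u_0^n$ and $b=y_0w_0^n$ lie in $\OO_{S'}$, and every solution in our pair of cosets has the form $(au^n,bw^n)$ with $u,w\in\OO_{S'}$. Different solutions give different ratios $u:w$. By (c), the total number of solutions is at most
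\[
n^{2r}(2^{33}n^2)^{8(s+2)}\le(2t)^{Ct}.
\]

Now suppose that $n\ge(2t)^{c_2}$. A solution of \eqref{E-unit} is determined by $X=-x/y$, because $y=1/(1-X)$ and $x=1/(1-X^{-1})$. Lemma \ref{L-large}, applied to the group generated by $\Gamma$ and $-1$, shows that at most $s(512t^2)^{20t}$ solutions have $h(X)\ge8s\log n$.

For the remaining solutions, both $x$ and $y$ belong to the set $E$ of elements of $\Gamma K^{*n}$ of height at most $9s\log n$. This set is finite, by Northcott's theorem. Take any $z_1,\dots,z_{2r}\in E$. The cube $[0,\sqrt n]^{2r}$ contains more than $n^r$ integer points, while $\Gamma K^{*n}/K^{*n}$ has order at most $n^r$. So there are integers $a_j$, not all zero and with $|a_j|\le\sqrt n$, such that
\[
z_1^{a_1}\cdots z_{2r}^{a_{2r}}=\gamma^n\qquad\text{for some }\gamma\in K^*.
\]
Then $h(\gamma)\le18rs(\log n)/\sqrt n$, so $\gamma$ is a root of unity, by \eqref{E-n2} and (b). Thus any $2r$ elements of $E$ are multiplicatively dependent. The remaining solutions therefore lie in a finitely generated subgroup of $K^*\times K^*$ of rank less than $4r$, and so number at most $2^{32r}$.
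\end{proof}

\begin{proof}[Proof of Corollary \ref{C-2}]
Let $\Delta$ be the group of those $z\in K^*$ for which $z\OO_S$ is the $n$-th power of a fractional ideal. Then $\Delta/\OO_S^*K^{*n}$ is isomorphic to the $n$-torsion subgroup of the class group of $\OO_S$, which can be generated by $\rho$ elements. Hence $\Delta=\Gamma K^{*n}$ for a group $\Gamma$ generated by $s+\rho$ elements.

Let $e_1,e_2\in\OO_S$ be two roots of $f$. Since the discriminant is a unit, so are $f'(e_1)$, $f'(e_2)$ and $e_2-e_1$. Suppose that $f(x)=\eps y^n$. For $i=1,2$ we have
\[
\frac{f(x)}{x-e_i}\equiv f'(e_i)\pmod{x-e_i},
\]
so that $x-e_i$ and $f(x)/(x-e_i)$ are coprime. It follows that $x-e_i\in\Delta$. Therefore
\[
\frac{x-e_1}{e_2-e_1}+\frac{e_2-x}{e_2-e_1}=1
\]
is a solution of \eqref{E-unit}. It determines $x$, and Theorem \ref{T-2} gives the result.
\end{proof}

\section{Proof of Theorem \ref{T-3}}\label{S-pf3}

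Fix an extension of $|\cdot|_v$ to $\Kb$. We begin with a version of Roth's theorem in which each approximation has its own target.

For a multi-index $i=(i_1,\dots,i_m)$, let $\partial_i=\prod_j\frac1{i_j!}(\partial/\partial x_j)^{i_j}$. Given positive integers $d_1,\dots,d_m$, the {\it index} of a nonzero polynomial $P(x_1,\dots,x_m)$ at a point is the least value of $\sum_ji_j/d_j$ for which $\partial_iP$ does not vanish there. We write $h(P)$ for the projective height of the vector of coefficients of $P$. The following two results are standard.

\begin{Lem}[{\cite[Lemma 6.3.4]{BG}}]\label{L-aux}
Let $\alpha_1,\dots,\alpha_m$ lie in an extension of $K$ of degree at most $D$, and let $\tau>0$ satisfy $D\tau^m/m!\le\frac12$. Then, for all sufficiently large $d_1,\dots,d_m$, there is a nonzero $P\in K[x_1,\dots,x_m]$ of degree at most $d_j$ in $x_j$, with index at least $\tau$ at $(\alpha_1,\dots,\alpha_m)$, and with $h(P)\le\sum_j(h(\alpha_j)+1)d_j$.
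\end{Lem}

\begin{Lem}[{Roth's lemma \cite[Lemma 6.3.7]{BG}}]\label{L-Roth}
Let $P\in\Kb[x_1,\dots,x_m]$ be nonzero, of degree at most $d_j$ in $x_j$. Let $\beta_1,\dots,\beta_m\in\Kb$ and $0<\sigma\le\frac12$. Suppose that $d_{j+1}\le\sigma d_j$ for $j<m$, and that
\[
\min_jd_jh(\beta_j)\ge\sigma^{-1}\bigl(h(P)+4md_1\bigr).
\]
Then the index of $P$ at $(\beta_1,\dots,\beta_m)$ is at most $2m\sigma^{1/2^{m-1}}$.
\end{Lem}

\begin{Prop}\label{P-Roth}
Let $m\ge2$ and $h_0\ge1$. Let $\alpha_1,\dots,\alpha_m$ be nonzero numbers of height at most $h_0$, lying in an extension of $K$ of degree at most $D$. Let $\kappa\ge24(2D)^{1/m}$, and put $M=\kappa^{2^m}$. Then there are no $\beta_1,\dots,\beta_m\in K$ such that
\[
h(\beta_1)\ge Mh_0,\qquad h(\beta_{j+1})\ge Mh(\beta_j)\quad(1\le j<m),
\]
and
\begin{equation}\label{E-close}
\log|\beta_j/\alpha_j-1|_v\le-\kappa h(\beta_j)\quad(1\le j\le m).
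\end{equation}
\end{Prop}

\begin{proof}
Suppose that such numbers exist, and write $\alpha=(\alpha_1,\dots,\alpha_m)$ and $\beta=(\beta_1,\dots,\beta_m)$. Put
\[
\tau=8m/\kappa,\qquad\sigma=(2/\kappa)^{2^{m-1}}.
\]
Then $\tau^m/m!\le(8e/\kappa)^m\le1/(2D)$ and $M\sigma=(2\kappa)^{2^{m-1}}\ge12m$. Let $N$ be large, and put $d_j=\lfloor N/h(\beta_j)\rfloor$. Then
\[
N/2\le d_jh(\beta_j)\le N,\qquad d_{j+1}/d_j\le2/M\le\sigma,\qquad d_1\le d_1h_0\le N/M.
\]

Lemma \ref{L-aux} gives a polynomial $P$ with index at least $\tau$ at $\alpha$ and with $h(P)\le2mN/M$. Since $h(P)+4md_1\le6mN/M\le\sigma N/2$, Lemma \ref{L-Roth} shows that the index of $P$ at $\beta$ is at most $4m/\kappa=\tau/2$. So some derivative $Q=\partial_\mu P$ has $Q(\beta)\ne0$ and has index at least $\tau/2$ at $\alpha$. Also
\[
h(Q)\le h(P)+md_1\log2\le3mN/M.
\]

Write $Q=\sum_kc_kx^k$ in multi-index notation, and for each place $w$ of $K$ put
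\[
B_w=\max_k|c_k|_w\prod_j\max\{1,|\beta_j|_w\}^{d_j}.
\]
As $Q$ has at most $2^{md_1}$ terms, the usual estimates at the finite and infinite places give
\begin{equation}\label{E-others}
\prod_{w\ne v}|Q(\beta)|_w\le2^{md_1}\prod_{w\ne v}B_w.
\end{equation}
At the place $v$ we put $\eps_j=\beta_j/\alpha_j-1$ and expand
\[
Q(\beta)=\sum_i\eps^i\sum_k\binom kic_k\alpha^k.
\]
The inner sum is $\alpha^i\partial_iQ(\alpha)$, which vanishes unless $\sum_ji_j/d_j\ge\tau/2$. For the indices $i$ that remain, \eqref{E-close} gives
\[
\log|\eps^i|_v\le-\kappa\sum_j\frac{i_j}{d_j}\,d_jh(\beta_j)\le-\kappa\cdot\frac\tau2\cdot\frac N2=-2mN.
\]
Further, $|\eps_j|_v\le\frac12$, so that $|\alpha_j|_v\le2|\beta_j|_v$. The binomial coefficients $\binom ki$, taken over all $i$ and $k$, have sum at most $4^{md_1}$. Hence
\[
|Q(\beta)|_v\le8^{md_1}e^{-2mN}B_v.
\]
Combining this with \eqref{E-others} and the product formula for $Q(\beta)\in K^*$, we get
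\[
0\le md_1\log16-2mN+h(Q)+\sum_jd_jh(\beta_j)\le\frac{6mN}M-mN<0,
\]
a contradiction.
\end{proof}

From now on $\delta$ and $n$ are as in Theorem \ref{T-3}. We call $X\in K^*$ {\it admissible} if it satisfies \eqref{E-adm}, whether or not it lies in $\Gamma K^{*n}$, and we put $H_0=4\delta^{-1}\log n$. By Northcott's theorem, the admissible numbers can be listed in order of nondecreasing height.

Let $q$ be any integer with
\begin{equation}\label{E-q}
2^{15}\delta^{-2}\le q\le n.
\end{equation}
If $X$ is admissible then $X\ne1$, and logarithmic differentiation of $T^q-X$ at $T=1$ gives
\[
\sum_{\xi^q=X}\frac1{1-\xi}=\frac q{1-X}.
\]
Since $|q|_v\ge1/q$, some root $\xi$ has $|\xi-1|_v\le q^2|X-1|_v$. We fix such a root and call it $\xi_q(X)$. By \eqref{E-adm},
\begin{equation}\label{E-xi}
\log|\xi_q(X)-1|_v\le-\tfrac12\delta h(X),\qquad\text{while}\qquad h(\xi_q(X))=h(X)/q.
\end{equation}
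The next three lemmas hold for every $q$ satisfying \eqref{E-q}. The first is a Liouville inequality.

\begin{Lem}\label{L-Liou}
Let $X_1,\dots,X_k$ be admissible and of height at least $H$, where $H\ge H_0$. Let $a_1,\dots,a_k$ be integers with $\sum_j|a_j|\le n/8$. If the number $\gamma=\prod_j\xi_q(X_j)^{a_j}$ lies in $K$ and is not $1$, then $h(\gamma)\ge\delta H/4$.
\end{Lem}

\begin{proof}
Put $A=\sum_j|a_j|$ and $\eta=e^{-\delta H/2}\le n^{-2}$. By \eqref{E-xi} we have $|\xi_q(X_j)^{\pm1}-1|_v\le2\eta$. As $2A\eta\le1$, it follows that
\[
|\gamma-1|_v\le(1+2\eta)^A-1\le4A\eta\le n\eta/2.
\]
On the other hand $\gamma-1\in K^*$, so $|\gamma-1|_v\ge e^{-h(\gamma-1)}\ge\frac12e^{-h(\gamma)}$. Hence $h(\gamma)\ge\delta H/2-\log n\ge\delta H/4$.
\end{proof}

\begin{Lem}\label{L-int}
Let $m\ge2$ and $h_0\ge1$, put $R=q^{2^m+1}$, and let $L$ be an extension of $K$ of degree at most $q^{m/2}$. Consider the admissible $X$ for which
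\[
\xi_q(X)=\beta/\alpha\quad\text{with some }\beta\in K^*\text{ and }\alpha\in L^*,\ h(\alpha)\le h_0.
\]
Those of their heights that are at least $Rh_0$ can be covered by at most $m-1$ intervals $[H,RH)$ with $H\ge H_0$.
\end{Lem}

\begin{proof}
Choose the intervals one after another, starting each at the least height not yet covered. If $m-1$ of them do not suffice, we obtain numbers $X_1,\dots,X_m$ of the kind considered, with
\[
h(X_1)\ge Rh_0,\qquad h(X_{j+1})\ge Rh(X_j).
\]
Write $\xi_q(X_j)=\beta_j/\alpha_j$ as in the statement. Then $h(\beta_j)$ differs by at most $h_0$ from $h(X_j)/q$, which is at least $2h_0$. So
\begin{equation}\label{E-hb}
\frac{h(X_j)}{2q}\le h(\beta_j)\le\frac{2h(X_j)}q.
\end{equation}
Take $\kappa=\delta q/4$ and $D=q^{m/2}$. By \eqref{E-q} we have $\kappa\ge24\sqrt{2q}\ge24(2D)^{1/m}$. Since $\kappa\le q/4$, we also have $M=\kappa^{2^m}\le R/(4q)$. Thus \eqref{E-hb} gives $h(\beta_1)\ge Mh_0$ and $h(\beta_{j+1})\ge Mh(\beta_j)$, while \eqref{E-xi} and \eqref{E-hb} give \eqref{E-close}. This contradicts Proposition \ref{P-Roth}.
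\end{proof}

Taking one root at a time, we recover a bound of the classical kind, which is linear in the exponent.

\begin{Lem}\label{L-coset}
Each coset of $K^{*q}$ in $K^*$ contains at most $20q$ admissible numbers.
\end{Lem}

\begin{proof}
As $X$ runs over the admissible numbers in the coset, the roots $\xi_q(X)$ fall into at most $q$ cosets of $K^*$ in $\Kb^*$. It is enough to show that each of these accounts for at most $20$ numbers $X$. Fix one of them, and let $X_0$ have least height among the corresponding $X$.

Apply Lemma \ref{L-int} with $m=2$, $\alpha=1/\xi_q(X_0)$, $L=K(\alpha)$ and $h_0=h(X_0)$. It shows that the heights of our numbers lie in two intervals of the form $[H,q^5H)$, one of which starts at $h(X_0)$.

Now let $X\ne X'$ be two of these numbers, with $h(X)\le h(X')$. Lemma \ref{L-Liou}, applied to $\gamma=\xi_q(X')/\xi_q(X)$, gives $2h(X')/q\ge h(\gamma)\ge\delta h(X)/4$. Hence, by \eqref{E-q},
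\[
h(X')\ge\tfrac18\delta q\,h(X)\ge\sqrt q\,h(X).
\]
So each of the two intervals accounts for at most $10$ numbers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-3}]
By a {\it solution} we mean an admissible element of $\Gamma K^{*n}$. Put $p_0=2^{15}r^2\delta^{-2}$.

Suppose first that every prime factor of $n$ is less than $p_0$. Let $q$ be the least divisor of $n$ satisfying \eqref{E-q}. Removing one prime factor from $q$ takes it below $2^{15}\delta^{-2}$, so $q<p_0^2$. The solutions lie in $\Gamma K^{*q}$, which is a union of at most $q^r$ cosets of $K^{*q}$. By Lemma \ref{L-coset}, they number at most $20q^{r+1}\le20p_0^{4r}\le(256r/\delta)^{20r}$.

We may therefore assume that $n$ has a prime factor $p\ge p_0$. Then $p$ satisfies \eqref{E-q}, and for every solution $X$ the root $\xi_p(X)$ lies in the group
\[
G=\{\xi\in\Kb^*:\xi^p\in\Gamma K^{*p}\}.
\]
This group is generated by $K^*$, a primitive $p$-th root of unity, and one $p$-th root of each generator of $\Gamma$. Hence
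\begin{equation}\label{E-G}
[G:K^*]\le p^{r+1}\qquad\text{and}\qquad[K(G):K]\le p^{r+1}.
\end{equation}
Call an interval $[H,p^{1/4}H]$ with $H\ge H_0$ {\it short}. We first count the solutions with height in one short interval, and then cover all the heights by short intervals.

Put $k=4r+4$, and let $X_1,\dots,X_k$ be solutions with heights in the short interval $[H,p^{1/4}H]$. From $p\ge p_0$ we get $k\le8r\le\delta\sqrt p/8$. The cube $[0,p^{1/4}]^k$ contains more than $p^{r+1}$ integer points. So by \eqref{E-G} there are integers $a_j$, not all zero and with $|a_j|\le p^{1/4}$, such that
\[
\gamma=\prod_{j=1}^k\xi_p(X_j)^{a_j}\in K^*.
\]
Here $\sum_j|a_j|\le kp^{1/4}\le n/8$, and by \eqref{E-xi}
\[
h(\gamma)\le kp^{1/4}\cdot\frac{p^{1/4}H}p\le\frac{\delta H}8.
\]
Lemma \ref{L-Liou} forces $\gamma=1$. Taking $p$-th powers, we see that $X_1,\dots,X_k$ are multiplicatively dependent.

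Thus the finitely many solutions with height in a given short interval generate a subgroup of $K^*$ of rank less than $k$. Its torsion subgroup is cyclic, so it can be generated by $k$ elements. We now change to the exponent $q_0=\lceil2^{15}\delta^{-2}\rceil$, which satisfies \eqref{E-q} and does not depend on $n$. Our subgroup meets at most $q_0^k$ cosets of $K^{*q_0}$. By Lemma \ref{L-coset}, each short interval therefore contains the heights of at most
\begin{equation}\label{E-short}
20q_0^{4r+5}
\end{equation}
solutions.

Next, list the solutions in order of nondecreasing height. Select those whose image in $\Gamma K^{*p}/K^{*p}$ is not in the subgroup generated by the images of the earlier ones. This quotient is a vector space over $\Z/p\Z$ of dimension at most $r$, so the selected solutions are $Y_1,\dots,Y_l$, say, with $0\le l\le r$. Put $H_i=h(Y_i)$ for $1\le i\le l$. For $0\le i\le l$, let $\mathcal X_i$ be the set of solutions $X$ such that exactly $i$ of the selected solutions occur no later than $X$ in the list. Every $X\in\mathcal X_i$ has $h(X)\ge H_i$, and can be written as
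\[
X=Y_1^{b_1}\cdots Y_i^{b_i}\beta^p\qquad\text{with }0\le b_j<p\text{ and }\beta\in K^*.
\]
The number $\alpha=\beta/\xi_p(X)$ lies in $K(G)$ and satisfies $\alpha^p=Y_1^{-b_1}\cdots Y_i^{-b_i}$. Hence $h(\alpha)\le rH_i$.

By \eqref{E-G}, we can apply Lemma \ref{L-int} with $q=p$, $m=2r+2$, $L=K(G)$ and $h_0=rH_i$. With $R=p^{2^m+1}$, it shows that the heights of the elements of $\mathcal X_i$ are covered by $[H_i,rRH_i)$ and at most $m-1$ intervals $[H,RH)$. As $r\le p$, each of these intervals is covered by $4(2^m+2)\le2^{m+3}$ short intervals. So the heights of all the solutions are covered by at most
\[
(r+1)m2^{m+3}=(r+1)^22^{2r+6}\le2^{4r+6}
\]
short intervals. By \eqref{E-short}, and since $q_0\le2^{16}\delta^{-2}$, the number of solutions is at most
\[
2^{4r+6}\cdot20q_0^{4r+5}\le2^{15r}q_0^{9r}\le(256/\delta)^{20r}.\qedhere
\]
\end{proof}

\section{Forms with more than two terms}\label{S-more}

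It is natural to ask whether the number of classes of solutions of \eqref{E-TM}, when finite, is always bounded in terms of $s$ and the number of terms of $F$. Theorem \ref{T-1} answers this when the exponents have a common factor comparable with the degree, as they do for the trinomials $ax^{2n}+bx^ny^n+cy^{2n}$.

\begin{Prop}\label{P-more}
Let $n\ge3$, and let $F(x,y)=F_0(x^n,y^n)$, where $F_0\in\OO_S[U,V]$ is a form of degree $g$ with at least two terms. Then \eqref{E-TM} has at most $(2gs)^{Cgs}$ classes of solutions.
\end{Prop}

\begin{proof}
The polynomial $F_0(T,1)$ has a root $\theta\ne0$. Let $S'$ consist of the places of $K(\theta)$ above $S$, together with at most one more, chosen so that the fractional ideal of $\OO_{S'}$ generated by $1$ and $\theta$ is principal. Let $1/a$ be a generator of this ideal, and put $b=-a\theta$. Then $a$ and $b$ generate the unit ideal of $\OO_{S'}$. By Gauss's lemma, $aU+bV$ divides $F_0$ in $\OO_{S'}[U,V]$. So every solution of \eqref{E-TM} has $ax^n+by^n\in\OO_{S'}^*$. Different classes give different ratios $x:y$, and $|S'|\le gs+1$. The result now follows from Theorem \ref{T-1}.
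\end{proof}

For a general trinomial of degree $n$ our argument breaks down at two points. The roots no longer differ by roots of unity, so we have no analogue of the box argument leading to \eqref{E-short}. Moreover, if the Galois group is the full symmetric group, then $m$ distinct roots generate a field of degree $n(n-1)\cdots(n-m+1)\ge(n/e)^m$. Proposition \ref{P-Roth} then requires an exponent $\kappa>n$, which is more than the equation provides. We leave the question open for these trinomials, even over $\Z[i]$.

\end{document}
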